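\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, mathtools}
\usepackage{a4wide}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Ordinary primes in large weight and level]{Ordinary primes for cusp forms, uniformly in the weight and the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the average number of $p$-ordinary eigenforms in a space of cusp forms from below by a constant that does not decay with the weight or the level. For example, for every large even $k$ the primes at which some eigenform of level one and weight $k$ is ordinary have lower logarithmic density at least $1/(30\log k)$. Under Maeda's conjecture the same bound holds for each eigenform. Unconditionally, we deduce that there are arbitrarily many eigenforms of level one and distinct weights which are simultaneously ordinary at a set of primes of positive upper density. These results follow from a lower bound for the failure of holomorphic cusp forms to be magnetic.
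\end{abstract}

\maketitle

\section{Introduction and statements of results}

Little is known about the primes $p$ that divide the $p$-th Fourier coefficient of a cusp form. Fix an embedding $\overline{\Q}\to\overline{\Q}_p$ for every prime $p$. A newform $f=\sum c_f(n)q^n$ is called \emph{ordinary} at $p$ if $c_f(p)$ is a $p$-adic unit. If $f$ has no complex multiplication, this should happen for a set of primes of density one, see \cite{gouvea} for heuristics and data. In weights $2$ and $3$ one can use Deligne's bound to find an ordinary conjugate of $f$ at a set of primes of density one \cite[Lemma 3.2]{gee}. In weight $k\geq4$ that bound leaves too much room.

The question is closely related to \emph{magnetic} modular forms, whose $n$-th coefficient is divisible by a positive power of $n$. Examples were found by Broadhurst and Zudilin \cite{broadhurstzudilin}, Li and Neururer \cite{lineururer}, and Pa\c{s}ol and Zudilin \cite{pasolzudilin}, and L\"obrich and Schwagenscheidt \cite{loebrichschwagenscheidt} constructed infinite families from positive definite binary quadratic forms. All these forms have poles. For a holomorphic newform, the ordinary primes are the obstruction to the integrality of the primitive $\sum c_f(n)q^n/n$. Calegari, Dimitrov, and Tang \cite[\S15.5]{cdt} pointed out the link between ordinary primes and denominators of Eichler integrals. Very recently, Wang, Yi, and Zhang \cite{wyz} used it to prove that the ordinary primes of Ramanujan's $\Delta$-function have lower density greater than $1/500$. Their constant comes from an explicit calculation in weight $12$, and the $2$-adic gain on which it rests is inversely proportional to the weight.

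Here we prove a bound which does not deteriorate when the weight or the level grows. It depends only on the proportion of the space of cusp forms that is occupied by the forms in question. Throughout, $k\geq4$ is even, $N\in\N$, and $\iota$ is the index of $\Gamma_0(N)$ in $\SL_2(\Z)$. We put
\[
\delta_{k,N}:=\frac{(k-1)\iota}{12},\qquad \kappa_\ell:=\frac{\log\ell}{2(\ell^2-1)}.
\]
The first number is the main term in the dimension formula for $S_k(\Gamma_0(N))$. Our basic result does not involve Hecke eigenforms.

\begin{theorem}\label{theorem rank}
Let $\ell\geq5$ be a prime and let $\varepsilon>0$. There is a constant $C=C(\ell,\varepsilon)$ with the following property. Suppose that $\ell\nmid N$, and that $f_1,\dots,f_d\in S_k(\Gamma_0(N))$ are linearly independent forms with integral coefficients, where $d\geq C\log(kN)$. Let $r(p)$ be the dimension of the subspace of $\F_p[[q]]$ spanned by the series $\sum_{m\geq1}c_{f_i}(pm)q^m$. Then
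\[
\liminf_{x\to\infty}\frac1x\sum_{p\leq x}\min\left(r(p),\frac xp\right)\log p\ \geq\ (1-\varepsilon)\,\kappa_\ell\,\frac{d}{\delta_{k,N}}.
\]
\end{theorem}

If the $f_i$ were magnetic, every $r(p)$ would vanish. We prove Theorem~\ref{theorem rank} in Section~\ref{section proof rank}.

To state the consequences for ordinary primes, we define the \emph{lower logarithmic density} of a set $S$ of primes as
\[
\liminf_{x\to\infty}\frac1{\log x}\sum_{p\in S,\ p\leq x}\frac{\log p}{p},
\]
and the upper logarithmic density likewise. The set of all primes has density one.

\begin{theorem}\label{theorem ordinary}
Let $\ell,\varepsilon,C$ be as above, with $\ell\nmid N$. Let $\mathcal F$ be a Galois stable set of $d\geq C\log(kN)$ newforms in $S_k(\Gamma_0(N))$, and let $o(p)$ be the number of forms in $\mathcal F$ which are ordinary at $p$. Then
\begin{align}\label{eq mean}
\liminf_{x\to\infty}\frac1{\log x}\sum_{\substack{p\leq x\\ o(p)>0}}\big(1+\log o(p)\big)\frac{\log p}{p}\ \geq\ (1-\varepsilon)\,\kappa_\ell\,\frac{d}{\delta_{k,N}}.
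\end{align}
In particular, the primes with $o(p)>0$ have lower logarithmic density at least
\[
\frac{(1-\varepsilon)\,\kappa_\ell}{1+\log d}\cdot\frac{d}{\delta_{k,N}}.
\]
\end{theorem}

The left-hand side of \eqref{eq mean} is at most $1+\log d$. Hence, for fixed $\ell$, the theorem is sharp up to a factor $O(\log d)$ whenever $\mathcal F$ fills a fixed proportion of the space. Since $\kappa_5>1/30$, we obtain explicit bounds for full spaces of newforms.

\begin{corollary}\label{corollary density}
There are absolute constants $k_0$ and $N_0$ such that the following holds.
\begin{enumerate}
\item For every even $k\geq k_0$, the primes at which some eigenform in $S_k(\SL_2(\Z))$ is ordinary have lower logarithmic density at least $1/(30\log k)$.
\item For every prime $N\geq N_0$ and every even $k\geq4$, the primes at which some newform in $S_k(\Gamma_0(N))$ is ordinary have lower logarithmic density at least $1/(30\log(kN))$.
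\end{enumerate}
\end{corollary}

Maeda's conjecture \cite{hidamaeda} predicts that the eigenforms of level one and weight $k$ form a single Galois orbit. In any weight $k\geq k_0$ where this is true, part (1) says that each eigenform has an ordinary place above a proportion at least $1/(30\log k)$ of the primes.

Knowing that two forms both have a positive density of ordinary primes does not provide a common ordinary prime. The densities in Corollary~\ref{corollary density}, however, are large enough to force many overlaps.

\begin{corollary}\label{corollary simultaneous}
Let $s\in\N$ and $K\geq k_0$, and consider any set of more than $30(s-1)\log K$ even weights in $[k_0,K]$. Then there are $s$ eigenforms of level one, with distinct weights in this set, which are simultaneously ordinary at a set of primes of positive upper logarithmic density. In particular, for large $K$ there are at least $K/(61\log K)$ such eigenforms of weight at most $K$.
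\end{corollary}

\begin{remark}
These results fall short of the density one conjecture. They say nothing about a Galois orbit with fewer than $C\log(kN)$ elements, so they do not contain the theorem of \cite{wyz} on $\Delta$. Moreover, the forms in Corollary~\ref{corollary simultaneous} cannot be prescribed.
\end{remark}

The proof of Theorem~\ref{theorem rank} applies the product formula to a determinant of Fourier coefficients. From \cite{wyz} we take the idea of expanding depleted primitives as polynomials in a quasimodular function with overconvergent coefficients, which makes the determinant divisible by a large power of one prime, and also the use of Shidlovskii's lemma. Overconvergence was used earlier for Diophantine purposes by Calegari \cite{calegari}. Estimating the valuation of a determinant through a rank modulo $p$ is a standard device.

The new point is to use the primitives of many forms at once, and to use them linearly. Below the exponent $x$, each of these primitives can have a denominator $p$ only at the same $x/p$ exponents. So the cost of $p$ is governed by $\min(r(p),x/p)$, while the size of the determinant grows with $d$. This saves a factor of about $d$, which offsets the factor $k\iota$ that is lost at $\ell$. In large weight one also needs more columns than modular multipliers can supply. We get them from quasimodular multipliers whose depth is a small fraction of $k$.

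Section~\ref{section preliminaries} contains the facts we need about quasimodular forms and about primitives of cusp forms. The theorems and their corollaries are proved in the three sections that follow it.

\section{Preliminaries}\label{section preliminaries}

\subsection{Quasimodular forms}

Let $q=e^{2\pi i\tau}$ and $\theta=q\frac{d}{dq}$. We write $E_w$ for the Eisenstein series of level one and weight $w$ with constant term $1$, and we put $t=\Delta/E_4^3=q+O(q^2)$.

Let $\Gamma$ be one of the groups $\Gamma_0(n)$, and let $w$ be even. A meromorphic quasimodular form for $\Gamma$ of weight $w$ and depth at most $D$ is a sum $P=\sum_{b=0}^Dh_bE_2^b$, where $h_b$ is a meromorphic modular form of weight $w-2b$. The $h_b$ are determined by $P$, and we call $P$ holomorphic if all of them are holomorphic on $\H$ and at the cusps. Let $\gamma\in\Gamma$ have lower left entry $c\neq0$, and put $\xi=\gamma^{-1}\infty$. The transformation law of $E_2$ gives
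\begin{align}\label{eq transformation}
\big(c(\tau-\xi)\big)^{-w}P(\gamma\tau)=\sum_{b=0}^Dh_b(\tau)\left(E_2(\tau)+\frac{6}{\pi i(\tau-\xi)}\right)^b.
\end{align}
If $h$ is modular of weight $w-2b$, and $\vartheta h=\theta h-\frac{w-2b}{12}E_2h$ is its Serre derivative, then Ramanujan's identity $12\,\theta E_2=E_2^2-E_4$ yields
\begin{align}\label{eq derivative}
\theta(hE_2^b)=\frac{w-b}{12}\,hE_2^{b+1}+(\vartheta h)E_2^b-\frac b{12}\,E_4hE_2^{b-1}.
\end{align}

For even $w\geq0$ let $\mathcal Q_w(\Gamma)$ be the space of meromorphic quasimodular forms of weight $w$ and depth at most $w$. It has dimension $(w+1)[\SL_2(\Z):\Gamma]$ over $\C(t)$. The first term in \eqref{eq derivative} vanishes for $b=w$, and $\theta t$ is modular of weight $2$. Hence $\mathcal Q_w(\Gamma)$ is stable under $\frac{d}{dt}=(\theta t)^{-1}\theta$.

We will use the following form of Shidlovskii's lemma, see \cite[Chapter 3]{shidlovskii} or \cite[Theorem 3.2.8]{cdt}.

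\begin{lemma}\label{lemma shidlovskii}
Let $y_1,\dots,y_n\in\C[[t]]$ be linearly independent over $\C(t)$, and suppose that their $\C(t)$-span is stable under $\frac d{dt}$. Then there is a constant $B$ such that
\[
\ord_{t=0}(A_1y_1+\dots+A_ny_n)\leq nH+B
\]
for all $H\in\N$ and all $A_1,\dots,A_n\in\C[t]$ of degree less than $H$, not all zero.
\end{lemma}

\subsection{Primitives of cusp forms}

From now on $\ell\geq5$ is a prime not dividing $N$, and
\[
\Gamma=\Gamma_0(N),\qquad \Gamma'=\Gamma_0(N\ell^2).
\]
The index of $\Gamma'$ in $\SL_2(\Z)$ is $\ell(\ell+1)\iota$. Given $f_1,\dots,f_d$ as in Theorem~\ref{theorem rank}, we define
\begin{align}\label{eq primitives}
g_i=\sum_{\ell\nmid n}c_{f_i}(n)q^n,\qquad F_i=\sum_{\ell\nmid n}\frac{c_{f_i}(n)}{n}q^n.
\end{align}
We have $g_i(\tau)=f_i(\tau)-(f_i|T_\ell)(\ell\tau)+\ell^{k-1}f_i(\ell^2\tau)$, so $g_i\in S_k(\Gamma')$. A cusp form of level prime to $\ell$ which is a power series in $q^\ell$ vanishes \cite[Theorem 4.6.4]{miyake}. Therefore $g_1,\dots,g_d$ are linearly independent.

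\begin{lemma}\label{lemma independence}
Let $P_1,\dots,P_d$ be meromorphic quasimodular forms for $\Gamma'$ of weight $w$, and let $P_0$ be one of weight $w+k-2$. If $P_1F_1+\dots+P_dF_d=P_0$, then all $P_i$ vanish.
\end{lemma}

\begin{proof}
After multiplying by a modular form we may assume that the $P_i$ are holomorphic. For $g\in S_k(\Gamma')$ and $\xi\in\R$ put
\[
\mathcal E_g(\xi)=\int_\xi^{i\infty}g(z)(z-\xi)^{k-2}dz=(k-2)!\left(\frac{i}{2\pi}\right)^{k-1}\sum_{n\geq1}\frac{c_g(n)}{n^{k-1}}e^{2\pi in\xi}.
\]
Since $k\geq4$, the series converges absolutely by Deligne's bound. Thus $\mathcal E_g$ is continuous and has period $1$. Let $F(\tau)=2\pi i\int_{i\infty}^\tau g(z)dz$. For $\gamma\in\Gamma'$ with $c\neq0$ and $\xi=\gamma^{-1}\infty$, the substitution $z\mapsto\gamma z$ gives
\[
\big(c(\tau-\xi)\big)^{2-k}F(\gamma\tau)=\frac{2\pi i}{(\tau-\xi)^{k-2}}\left(\mathcal E_g(\xi)+\int_{i\infty}^\tau g(z)(z-\xi)^{k-2}dz\right).
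\]
The last integral is a polynomial in $\xi$.

Fix $\tau\in\H$ and evaluate the given relation at $\gamma\tau$. By \eqref{eq transformation} and the formula above, we obtain
\begin{align}\label{eq real relation}
\sum_{i=1}^dR_i(\xi)\mathcal E_{g_i}(\xi)=R_0(\xi).
\end{align}
Here the $R_i$ are rational functions without real poles which do not depend on $\gamma$, and $R_i(\infty)=P_i(\tau)$ for $1\leq i\leq d$. The points $\gamma^{-1}\infty$ are dense in $\R$, so \eqref{eq real relation} holds for all real $\xi$. Replacing $\xi$ by $\xi+n$ for all $n\in\Z$ shows that
\[
\sum_{i=1}^dR_i(y)\mathcal E_{g_i}(\xi)=R_0(y)
\]
as rational functions of $y$, for each $\xi\in\R$. Letting $y\to\infty$, we see that $\sum_iP_i(\tau)\mathcal E_{g_i}(\xi)$ is independent of $\xi$. Its Fourier expansion then gives $\sum_iP_i(\tau)g_i=0$, and hence $P_1(\tau)=\dots=P_d(\tau)=0$. Since $\tau$ was arbitrary, the lemma follows.
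\end{proof}

\subsection{The $\ell$-adic expansion of the primitives}

Let $E=E_{\ell-1}$, so that $E\equiv1\pmod\ell$. For a series with coefficients in $\Q_\ell$ we let $\ord_\ell$ be the infimum of the valuations of its coefficients. Choose a multiple $N'\geq5$ of $N$ prime to $\ell$. For $0<v<1$ let $X(v)$ be the part of the rigid curve $X_1(N')$ on which $E$ has valuation less than $v$. It consists of the ordinary locus, including the cusps, together with an open annulus in each supersingular residue disc. The space $M_w^\dagger$ of overconvergent forms of weight $w$ is the union over $v>0$ of the spaces of sections of $\omega^w$ on $X(v)$. We recall three facts.

\begin{enumerate}
\item[(a)] A classical form for $\Gamma'$ defines, through the canonical subgroup of order $\ell^2$, a section on $X(\frac1{\ell+1})$ with the same $q$-expansion. The operators $U_\ell$ and $V_\ell$ act on $M_w^\dagger$, and $U_\ell V_\ell=1$. See \cite[Chapter 3]{katz}.
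\item[(b)] Let $h$ be a section of $\omega^w$ on $X(v_0)$, and let $0<v<v_0$. Then $h=\sum_{j\geq0}E^{-j}b_j$ with holomorphic modular forms $b_j$ of weight $w+j(\ell-1)$ over $\Q_\ell$, such that $\ord_\ell(b_j)-jv$ is bounded below. See \cite[\S2.6]{katz}. For small or negative $w$ one first multiplies $h$ by a power of $E$.
\item[(c)] The operator $\theta^{k-1}$ maps $M_{2-k}^\dagger$ to $M_k^\dagger$. Its cokernel is the de Rham cohomology of $\mathcal H=\mathrm{Sym}^{k-2}H^1_{\mathrm{dR}}$ on a wide open neighbourhood of the ordinary locus, with logarithmic poles at the cusps, and has finite dimension. If $\theta^{k-1}h=g$, then a non-zero multiple of $h$ is the image in $\omega^{2-k}$ of a section $\sigma$ of $\mathcal H$ with $\nabla\sigma=g$. Here $g$ is viewed as an $\mathcal H$-valued differential. See Coleman \cite[\S\S4--5]{coleman}.
\end{enumerate}

The next proposition is a consequence of Coleman's theory. What matters to us is that the admissible range of $v$ depends on neither $k$ nor $N$. An explicit $2$-adic analogue for $\Delta$ is \cite[Proposition 4.1]{wyz}.

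\begin{proposition}\label{proposition expansion}
Let $0<v<\frac1{\ell+1}$. There is a constant $e$ such that, for $1\leq i\leq d$,
\[
F_i=\sum_{j\geq0}E^{-j}Q_{i,j},\qquad \ord_\ell(Q_{i,j})\geq jv-e,
\]
where $Q_{i,j}$ is a holomorphic quasimodular form for $\Gamma$ over $\Q_\ell$ of weight $k-2+j(\ell-1)$ and depth at most $k-2$.
\end{proposition}

\begin{proof}
We drop the index $i$. Since $U_\ell\theta^{k-1}=\ell^{k-1}\theta^{k-1}U_\ell$, the operator $U_\ell$ acts on the cokernel in (c). It is surjective by (a), and therefore bijective. As $U_\ell g=0$, we get $g=\theta^{k-1}h$ for some $h\in M_{2-k}^\dagger$.

Let $\sigma$ be the corresponding section of $\mathcal H$. Over a finite extension of $\Q_\ell$, the bundle $\mathcal H$ has a basis of horizontal sections on each supersingular disc. In this basis the components of $\sigma$ are Laurent series on a thin annulus at the boundary of the disc. By (a), their derivatives converge on the whole annulus cut out by $X(\frac1{\ell+1})$. Termwise integration preserves convergence on an open annulus. Hence $\sigma$ and $h$ extend to $X(\frac1{\ell+1})$.

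Replacing $h$ by its normalized trace, we may assume that $h$ has level $\Gamma$. Since $k\geq4$, we have $F=\theta^{k-2}h$. Applying \eqref{eq derivative} repeatedly, we obtain
\[
F=\sum_{b=0}^{k-2}h_bE_2^b.
\]
The Serre derivative is an algebraic differential operator, so $h_b$ is a section of $\omega^{k-2-2b}$ of level $\Gamma$ on $X(\frac1{\ell+1})$. Now expand each $h_b$ as in (b), and take the normalized trace to $\Gamma$ term by term. Since $\ell\nmid N'$, this lowers valuations by a bounded amount only.
\end{proof}

\section{The proof of Theorem~\ref{theorem rank}}\label{section proof rank}

Put
\[
L(x)=\sum_{p\leq x}\min\left(r(p),\frac xp\right)\log p.
\]
Choose $0<\eta<\frac14$, depending only on $\varepsilon$, such that
\begin{align}\label{eq eta}
\frac{1-3\eta}{(1+\eta)(1+2\eta)}\geq1-\varepsilon.
\end{align}
Let $D\geq0$ be the largest even integer not exceeding $\eta k$, and let $\mu=D+k-1$. Then $D+1\geq\eta k/2$, and
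\begin{align}\label{eq mu}
\mu\leq(1+2\eta)(k-1),\qquad \frac{\mu}{D+1}\leq\frac4\eta.
\end{align}
We take $C$ so large that the assumption $d\geq C\log(kN)$ implies
\begin{align}\label{eq d large}
d>\frac{4\ell(\ell+1)}{\eta^2}.
\end{align}
A second condition on $C$ will appear in Lemma~\ref{lemma archimedean}.

Let $H$ be an integer which tends to infinity. In this section the constants implied by the $O$-notation may depend on everything except $H$. Consider the multipliers
\begin{align}\label{eq multipliers}
P_{a,b,c}=\Delta(N\tau)^{\iota-a}E_4(N\tau)^{3a}\cdot(E_2E_4)^bE_6^{D-b}\cdot\Delta^cE_4^{3(H-c)},
\end{align}
where $0\leq a<\iota$, $0\leq b\leq D$, and $0\leq c<H$. They are holomorphic quasimodular forms for $\Gamma$ with integral coefficients, of weight $W=12H+12\iota+6D$ and depth at most $D$. Their number is
\[
G=(D+1)\iota H.
\]
We will work with the $M$ series $P_{a,b,c}F_i$, where
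\[
M=dG=\rho H,\qquad \rho=d(D+1)\iota,
\]
and we put $x=(1+\eta)M$.

\begin{lemma}\label{lemma rank}
If $H$ is large, every non-trivial linear combination of the series $P_{a,b,c}F_i$ vanishes to order at most $x$ at $q=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma independence} the sum
\[
\mathcal V=\mathcal Q_{D+k-2}(\Gamma')\oplus\bigoplus_{i=1}^d\mathcal Q_D(\Gamma)F_i\ \subset\ \C((t))
\]
is direct. For $P\in\mathcal Q_D(\Gamma)$ we have
\[
\frac{d}{dt}(PF_i)=\frac{dP}{dt}F_i+\frac{Pg_i}{\theta t},
\]
and the last term lies in $\mathcal Q_{D+k-2}(\Gamma')$. Hence $\mathcal V$ is stable under $\frac d{dt}$. By \eqref{eq mu} and \eqref{eq d large},
\[
\dim_{\C(t)}\mathcal V=\rho+\mu\ell(\ell+1)\iota<(1+\eta)\rho.
\]

Let $\Omega=E_{12\iota+5D}$. We can write $P_{a,b,c}F_i=E_4^{3H}\Omega\cdot t^c\,y_{a,b,i}$ with
\[
y_{a,b,i}=\Omega^{-1}\Delta(N\tau)^{\iota-a}E_4(N\tau)^{3a}(E_2E_4)^bE_6^{D-b}F_i\ \in\ \mathcal Q_D(\Gamma)F_i.
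\]
The function $j(N\tau)$ has degree $\iota$ over $\C(t)$. Therefore the $y_{a,b,i}$ are linearly independent over $\C(t)$. They are power series in $t$ which do not depend on $H$, and we complete them to a basis of $\mathcal V$ consisting of power series. Since $E_4^{3H}\Omega$ does not vanish at $q=0$, Lemma~\ref{lemma shidlovskii} bounds the order of vanishing by $H\dim\mathcal V+O(1)$. This is less than $x$ for large $H$.
\end{proof}

By Lemma~\ref{lemma rank} we can choose $M$ exponents in $[0,x]$ such that the corresponding coefficients of the series $P_{a,b,c}F_i$ form an invertible matrix $\mathcal M$. Each series gives one column. Let $T=\det\mathcal M\in\Q^\times$. We estimate $T$ at every place, starting with the denominators.

\begin{lemma}\label{lemma denominators}
We have
\[
-\sum_{p\neq\ell}\ord_p(T)\log p\leq G\,L(x)+O(M^{3/2}\log M).
\]
\end{lemma}

\begin{proof}
For $p>x$ the matrix $\mathcal M$ is $p$-integral. For $p\leq\sqrt x$ its entries have valuation at least $-\log x/\log p$. These small primes therefore contribute at most $M\sqrt x\log x$.

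Now let $\sqrt x<p\leq x$ and $p\neq\ell$. Up to the exponent $x$, the series $pF_i$ is $p$-integral, and its reduction modulo $p$ is
\[
\pi_i=\sum_{\substack{m\leq x/p\\ \ell\nmid m}}\frac{c_{f_i}(pm)}{m}\,q^{pm}\ \in\ \F_p[q].
\]
Let $s$ be the dimension of the span of $\pi_1,\dots,\pi_d$. Only $\lfloor x/p\rfloor$ monomials are available, so $s\leq x/p$. Moreover, $\pi_i$ is the image of $\sum_mc_{f_i}(pm)q^m$ under a linear map independent of $i$, so $s\leq r(p)$.

The multipliers have integral coefficients. Hence $p\mathcal M$ is $p$-integral, and its columns modulo $p$ are given by the series $P_{a,b,c}\,\pi_i$. These span a space of dimension at most $Gs$. It follows that $p^{M-Gs}$ divides $\det(p\mathcal M)=p^MT$, that is,
\[
\ord_p(T)\geq-Gs\geq-G\min\left(r(p),\frac xp\right).
\]
Summing over $p$ proves the lemma.
\end{proof}

To state the other two estimates we abbreviate
\[
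\Lambda=\frac{6\log\ell}{\ell^2-1}\cdot\frac{M^2}{\mu\iota}.
\]

\begin{lemma}\label{lemma ell}
We have $\ord_\ell(T)\log\ell\geq(1-2\eta)\Lambda-O(M)$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{proposition expansion} with $v=(1-\eta)/(\ell+1)$. It gives
\begin{align}\label{eq column expansion}
P_{a,b,c}F_i=\sum_{j\geq0}E^{-j}P_{a,b,c}Q_{i,j},
\end{align}
where the term of index $j$ has valuation at least $jv-e$. This term lies in the space $\mathcal U_j$ of all $E^{-j}Q$, where $Q$ is a holomorphic quasimodular form for $\Gamma$ over $\Q_\ell$ of weight $W+k-2+j(\ell-1)$ and depth less than $\mu$. We have $\mathcal U_j\subset\mathcal U_{j+1}$. The valence formula gives $\dim M_w(\Gamma)\leq w\iota/12+1$ for $w\geq0$, and hence
\[
\dim\mathcal U_j\leq\alpha+\beta j,\qquad \alpha=\mu\iota H+O(1),\qquad \beta=\frac{\mu\iota(\ell-1)}{12}.
\]
By \eqref{eq mu} and \eqref{eq d large} we have $\mu\iota H\leq4M/(\eta d)\leq\eta M/2$.

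Insert \eqref{eq column expansion} into each column of $\mathcal M$, and expand the determinant by multilinearity. The resulting series converges $\ell$-adically. Consider one of its terms, and let $j_1\leq\dots\leq j_M$ be the indices selected in the columns, arranged by size. The first $s$ of the selected series lie in $\mathcal U_{j_s}$. So the term vanishes unless $s\leq\alpha+\beta j_s$ for every $s$. In that case
\[
\sum_{s=1}^Mj_s\geq\frac1\beta\left(\frac{M^2}{2}-\alpha M\right)\geq(1-\eta)\frac{M^2}{2\beta}-O(M).
\]
Consequently
\[
\ord_\ell(T)\geq v(1-\eta)\frac{M^2}{2\beta}-O(M)=(1-\eta)^2\frac{6M^2}{(\ell^2-1)\mu\iota}-O(M),
\]
which implies the claim.
\end{proof}

\begin{lemma}\label{lemma archimedean}
If $C$ is large enough in terms of $\ell$ and $\eta$, then $\log|T|\leq\eta\Lambda+O(M\log M)$.
\end{lemma}

\begin{proof}
In this proof $A_1,A_2,A_3$ are absolute constants. On the circle $|q|=e^{-1/\rho}$, the Fourier expansions of $E_4$ and $E_6$ show that $|E_4|^3$ and $|E_6|^2$ are at most $A_1\rho^{12}$. The same bound then holds for $|\Delta|$. The series $P_{a,b,c}F_i$ is the product of $\Delta^cE_4^{3(H-c)}$ with one of finitely many functions which are holomorphic for $|q|<1$ and independent of $H$. Since $x\leq2\rho H$, Cauchy's formula shows that every entry of $\mathcal M$ is $O\big((A_1\rho^{12})^He^{2H}\big)$. Thus
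\[
\log|T|\leq A_2MH\log(2\rho)+O(M\log M).
\]
From $d\leq k\iota$, $D+1\leq k$, and $\iota\leq N^2$ we get $A_2\log(2\rho)\leq A_3\log(kN)\leq A_3d/C$. On the other hand, \eqref{eq mu} gives
\[
\frac{M^2}{\mu\iota}=MH\,\frac{d(D+1)}{\mu}\geq\frac\eta4\,MHd.
\]
Hence it suffices to take $C\geq A_3\ell^2/\eta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem rank}]
The product formula reads $\log|T|=\sum_p\ord_p(T)\log p$. Together with Lemmas~\ref{lemma denominators}, \ref{lemma ell}, and \ref{lemma archimedean}, it gives
\[
G\,L(x)\geq(1-3\eta)\Lambda-O(M^{3/2}\log M).
\]
We divide by $Gx=(1+\eta)M^2/d$ and use \eqref{eq mu} and \eqref{eq eta}. As $H\to\infty$, we obtain
\[
\frac{L(x)}{x}\geq\frac{1-3\eta}{(1+\eta)(1+2\eta)}\cdot\frac{6\log\ell}{\ell^2-1}\cdot\frac{d}{(k-1)\iota}-o(1)\geq(1-\varepsilon)\,\kappa_\ell\,\frac{d}{\delta_{k,N}}-o(1).
\]
The numbers $x=(1+\eta)\rho H$ form an arithmetic progression, and $L$ is non-decreasing. Therefore the same bound holds as $x\to\infty$ through all real numbers.
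\end{proof}

\section{The proof of Theorem~\ref{theorem ordinary}}

Since $\mathcal F$ is Galois stable, its span has a basis $f_1,\dots,f_d$ with integral coefficients. We claim that $r(p)=o(p)$ for all but finitely many $p$.

Exclude the primes dividing $N$, those modulo which the $f_i$ become linearly dependent, and those at which the change of basis between the $f_i$ and $\mathcal F$, or its inverse, is not integral. At any other prime, the reductions of the forms in $\mathcal F$ are linearly independent over $\overline{\F}_p$, and $r(p)$ is the dimension of the span of the reductions of the series $f|U_p$ for $f\in\mathcal F$. Now
\[
f|U_p\equiv f|T_p=c_f(p)f\pmod p.
\]
So $r(p)$ counts the $f\in\mathcal F$ for which $c_f(p)$ is a unit, as claimed.

For $r\geq1$ we have
\[
\int_p^\infty\min\left(r,\frac yp\right)\frac{dy}{y^2}=\int_p^{rp}\frac{dy}{py}+\int_{rp}^\infty\frac{r\,dy}{y^2}=\frac{1+\log r}{p}.
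\]
It follows that
\[
\int_1^xL(y)\frac{dy}{y^2}\leq\sum_{\substack{p\leq x\\ o(p)>0}}\big(1+\log o(p)\big)\frac{\log p}{p}+O(1).
\]
We divide by $\log x$ and apply Theorem~\ref{theorem rank} to the left-hand side. This gives \eqref{eq mean}. The bound for the density follows from $o(p)\leq d$. \qed

\section{The proofs of Corollaries~\ref{corollary density} and~\ref{corollary simultaneous}}

\begin{proof}[Proof of Corollary~\ref{corollary density}]
We take $\ell=5$ and $\varepsilon=1/500$. Then
\[
(1-\varepsilon)\kappa_5=\frac{499}{500}\cdot\frac{\log5}{48}>0.0334>\frac1{30}.
\]
Let $\mathcal F$ be the set of all newforms of weight $k$ and level $N$. For $N=1$ we have $d=k/12+O(1)$, and for prime $N$ we have $d=(k-1)(N-1)/12+O(1)$, with absolute implied constants. So $d/\delta_{k,N}\to1$ and $d/\log(kN)\to\infty$, as $k\to\infty$ in the first case, and as $N\to\infty$ uniformly in $k$ in the second. In both cases we eventually have $5\nmid N$ and $1+\log d\leq\log(kN)$. Now Theorem~\ref{theorem ordinary} gives the result.
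\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary simultaneous}]
Let $\mathcal K$ be the given set of weights. Let $n(p)$ be the number of $k\in\mathcal K$ for which some eigenform of level one and weight $k$ is ordinary at $p$. By Corollary~\ref{corollary density},
\[
\liminf_{x\to\infty}\frac1{\log x}\sum_{p\leq x}n(p)\frac{\log p}{p}\geq\frac{|\mathcal K|}{30\log K}>s-1.
\]
Since $n(p)\leq|\mathcal K|$, the primes with $n(p)\geq s$ have positive lower logarithmic density. At each of them there are $s$ ordinary eigenforms with distinct weights in $\mathcal K$. There are only finitely many such $s$-tuples, so one of them occurs for a set of primes of positive upper logarithmic density. For the last assertion, take for $\mathcal K$ the set of all even weights in $[k_0,K]$, which has $K/2+O(1)$ elements.
\end{proof}

\end{document}
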